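\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz}
\usetikzlibrary{cd}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmnonum}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\hat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\supp}{\operatorname{supp}}

\title[Thurston theory and Siegel disks]{Thurston theory\\ and Siegel disks:\\ bounded type implies quasidisk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Siegel disk with rotation number of bounded type is a quasidisk whenever the map is holomorphic near its closure. The map may have any order of growth and any set of singular values, or be defined only locally. The proof applies Thurston's pull-back to a quasiregular model, with a whole invariant curve as the marked set.

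In particular, a bounded type Siegel disk of an arbitrary entire function is a quasidisk if and only if it is bounded.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bogdanov \cite{B} developed a version of Thurston's iteration with infinitely many marked points in order to study escaping singular orbits. In this article we use one ingredient of that work, the pull-back under a quasiregular model, in a different part of transcendental dynamics, the geometry of rotation domains.

\subsection*{Siegel disks of transcendental maps}

The question whether Siegel disks are Jordan domains goes back to Douady and Sullivan. For rotation numbers of bounded type one expects more: the disk should be a \emph{quasidisk}, that is, the image of a round disk under a quasiconformal homeomorphism of the sphere.

For quadratic polynomials this follows from work of Douady, Ghys, Herman and \'Swi\c{a}tek \cite{D,Sw}. It was extended to cubic polynomials by Zakeri \cite{Z1}, to all polynomials by Shishikura (unpublished), and to all rational maps by Zhang \cite{Zh2}.

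In the transcendental setting the statement is known in particular families. Among them are $e^{2\pi i\theta}ze^z$ \cite{Ge}, the sine family \cite{Zh1}, the maps $(e^{2\pi i\theta}z+az^2)e^z$ \cite{KZ}, the maps $P\exp Q$ with polynomials $P,Q$ and a Siegel disk centered at the origin \cite{Z2}, and certain maps with at most three singular values \cite{CE}. The proofs compare the map with a circle map from a finite-dimensional family, so they depend on its global covering structure.

For general maps, Graczyk and \'Swi\c{a}tek \cite{GS} proved that a bounded type Siegel disk compactly contained in the domain of the map has a critical point on its boundary. Their theorem does not describe the boundary itself. This leaves the following question.

\smallskip
($\star$) \emph{Is every Siegel disk of bounded type whose closure lies in the domain of holomorphy a quasidisk?}
\smallskip

To the best of our knowledge, it was not known that such a disk is a Jordan domain, even for entire functions with finitely many singular values. We answer ($\star$) affirmatively.

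\subsection*{Thurston theory with an infinite marked set}

In \cite{B} a transcendental map is replaced by a quasiregular model whose dilatation is confined to a compact set. Conformal structures are pulled back under the model relative to an infinite marked set, and explicit geometric conditions confine them to a compact family. Our marked set is an invariant curve inside the Siegel disk, that is, the closure of a single orbit. The scheme is as follows.
\begin{enumerate}
\item Extend the map from a neighborhood of the disk to a quasiregular model of finite degree.
\item Use Thurston's pull-back to bound the degeneration of an arc of the marked curve by that of its forward images.
\item Find, at every scale, arcs that are much less degenerate than the worst one.
\item Conclude that all invariant curves lie in one compact family, and pass to the boundary of the disk.
\end{enumerate}
The fixed point argument of \cite{B} has no counterpart here, since our curves are invariant from the start.

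We measure degeneration by extremal width, as in the work of Kahn and Lyubich \cite{KL}, whose Quasi-Additivity Law is the main external input. The idea of spreading a degeneration along an invariant curve by their Covering Lemma, and of showing that it must then increase, is due to Dudko and Lyubich \cite{DL}. They treat quadratic polynomials, with bounds that are uniform in the rotation number. See \cite{Lim} for Herman rings and \cite{DLZ} for polynomials of higher degree.

\subsection*{Setup of Thurston iteration}

Item (1) is the content of Section~\ref{sec:setup}. The model has the form $F=R\circ\xi$, where $R$ is rational and $\xi$ is quasiconformal and conformal near the closed disk. Its iterates are not uniformly quasiregular, and we know nothing about its critical orbits. All the information we keep is a finite measure $\nu$ on the circle. It dominates harmonic measure as seen from the critical values of $R$ and from the support of the dilatation.

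\subsection*{Pull-back of widths}

For an arc $I$ of the marked curve, let $W_\lambda(I)$ be the width of the family of curves that join $I$ to the complement of the $\lambda$ times longer concentric arc. Let $\cK$ be the supremum of $W_5$. In Section~\ref{sec:pullback} we prove the following (see Theorem~\ref{thm:pullback} for the precise form).

\begin{thmnonum}
Let $j=O(1/|I|)$ and let $\cK$ be large in terms of $m$ and $\varepsilon$. If $W_m(F^j(I))\le\varepsilon\cK$, then $W_m(I)\le C\varepsilon^a\cK$. The positive constants $C,a$ do not depend on $m$.
\end{thmnonum}

The Covering Lemma cannot be applied to $F^j$, which is not holomorphic and has unbounded degree. We therefore replace $R$ by a homeomorphism at every step where the arc has small $\nu$-measure. Thurston's pull-back along the resulting sequence produces a rational map of bounded degree, and it changes the relevant width only by a bounded amount. This step is the main new ingredient.

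\subsection*{Compact family of curves}

Item (3) involves no dynamics and is treated in Section~\ref{sec:geometry}. In Section~\ref{sec:compact} we combine it with item (2) to get an inequality $\cK\le\cK/2+C$, where $C$ does not depend on the invariant curve.

\subsection*{Quasidisk Theorem}

We can now state the main result. Rotation disks are defined in Subsection~\ref{subsec:rot}; every Siegel disk is one.

\begin{thm}[Quasidisk Theorem]\label{thm:main}
Let $U\subset\Ch$ be open and $f:U\to\Ch$ be holomorphic. Let $\Delta$ be a rotation disk of $f$ with rotation number of bounded type, and assume that $\overline\Delta\subset U$. Then the linearizing map $\D\to\Delta$ extends to a quasiconformal homeomorphism of $\Ch$. In particular, $\Delta$ is a quasidisk.
\end{thm}

For entire functions this gives a complete answer.

\begin{cor}[Entire functions]\label{cor:entire}
Let $\Delta$ be a periodic Siegel disk of bounded type of an entire function. The following are equivalent:
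\begin{enumerate}
\item $\Delta$ is bounded;
\item $\Delta$ is a quasidisk;
\item $\Delta$ is a Jordan domain in $\Ch$.
\end{enumerate}
\end{cor}

\begin{cor}[Herman rings]\label{cor:ring}
Let $\mathcal A$ be an annulus of finite modulus, and let $f$ be holomorphic near $\overline{\mathcal A}$, with values in $\Ch$. If $f|_{\mathcal A}$ is conformally conjugate to a rotation of bounded type, then both boundary components of $\mathcal A$ are quasicircles.
\end{cor}

Both hypotheses of Theorem~\ref{thm:main} are needed. For $\theta$ of bounded type, the Siegel disk of $e^{2\pi i\theta}(e^z-1)$ is unbounded by \cite{GS}, since the map has no critical points. Hence it is not a Jordan domain. On the other hand, a Siegel quasidisk with a critical point on its boundary always has bounded type \cite{P}.

\section{Prerequisites}

\subsection{Rotations of bounded type}\label{subsec:rot}

Write $\T=\mathbb R/\mathbb Z$. Arcs are closed. We denote by $|I|$ the length of an arc $I\subset\T$, and by $\lambda I$ the concentric arc of length $\lambda|I|$.

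\begin{defn}[Rotation disk, bounded type]
A domain $\Delta$ is a \emph{rotation disk} of $f$ with rotation number $\theta\notin\mathbb Q$ if there is a conformal isomorphism $h:\D\to\Delta$ with $f(h(z))=h(e^{2\pi i\theta}z)$. The number $\theta$ has \emph{bounded type} if $\operatorname{dist}(k\theta,\mathbb Z)\ge c/k$ for some $c>0$ and all $k\ge1$.
\end{defn}

\begin{lmm}[Distribution of orbits]\label{lmm:rot}
For $\theta$ of bounded type there is $A\ge1$ such that for every arc $J$ and every $x\in\T$:
\begin{enumerate}
\item $x+k\theta\in J$ for some $0\le k\le A/(4|J|)$;
\item $J$ contains at most $1+Aj|J|$ of the points $x+k\theta$, $0\le k\le j$.
\end{enumerate}
\end{lmm}
\begin{proof}
Let $q_n$ be the denominators of the convergents of $\theta$. The first $q_n$ points of an orbit leave gaps of length at most $3/q_n$, and $q_{n+1}/q_n$ is bounded. This gives (1). The points in (2) are $c/j$-separated.
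\end{proof}

\subsection{Widths}

Standard references are \cite{A,LV}. Write $\cD(u,v)=\int\nabla u\cdot\nabla v$ and $\cD(u)=\cD(u,u)$.

\begin{defn}[Width, potential]
Let $B,P$ be disjoint subsets of a compact Riemann surface (possibly bordered), each a finite union of non-degenerate continua. The \emph{width} $W(B,P)$ is the minimum of $\cD(u)$ over continuous Sobolev functions with $u=1$ on $B$ and $u=0$ on $P$. The minimizer is the \emph{potential} of $(B,P)$.
\end{defn}

The width equals the extremal width of the family of curves joining $B$ to $P$. It is monotone and subadditive in $B$ and in $P$. Taking full preimages under a holomorphic branched covering of degree $N$ multiplies it by $N$. For a $K$-quasiregular covering the factor is at most $KN$.

Suppose that $B,P$ bound an annulus, and let $p$ be the potential. Then for $0<t<1$ the set $\{p>t\}$ is a Jordan domain, and
\begin{equation}\label{eq:level}
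\cD\Big(\frac{(p-t)_+}{1-t}\Big)=\frac{\cD(p)}{1-t}.
\end{equation}

We also use the following identity. If $u$ is the potential of $(B,P)$ and $\chi$ is a Lipschitz function with $\chi=1$ on $B$, then
\begin{equation}\label{eq:cut}
\cD(\chi u)=\cD(u)+\int u^2|\nabla\chi|^2 .
\end{equation}
Indeed, $|\nabla(\chi u)|^2=u^2|\nabla\chi|^2+\nabla u\cdot\nabla(\chi^2u)$. The function $\chi^2u-u$ vanishes on $B\cup P$, so $\cD(u,\chi^2u)=\cD(u)$.

\subsection{Harmonic measure and flux}

Let $\Gamma\subset\Ch$ be an analytic Jordan curve and $J\subset\Gamma$ an arc. For $z\notin\Gamma$, let $\omega(z,J)$ be the harmonic measure of $J$ in the component of $\Ch\setminus\Gamma$ containing $z$. On $\Gamma$ we put $\omega(\cdot,J)=1$ in the interior of $J$, and $0$ elsewhere.

Identify each side of $\Gamma$ with a half-plane. The expression $dx\,dy/\pi(x-y)^2$ then defines a measure on $\Gamma\times\Gamma$. Let $\cL$ be the sum of these two measures. For disjoint arcs, $\cL(J\times J')$ is the flux of $\omega(\cdot,J)$ through $J'$, counted from both sides.

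\begin{lmm}[Flux estimate]\label{lmm:flux}
Let $I$ be an arc in the interior of an arc $J\subset\Gamma$, let $P=\overline{\Gamma\setminus J}$, and let $u$ be the potential of $(I,P)$. Let $\sigma$ be the measure on $P$ given by the sum of the two inward normal derivatives of $u$. Then $\sigma(P)=W(I,P)$, and
\[
\cL(I\times Y)\le\sigma(Y)\le\cL(J\times Y)\qquad\text{for every arc }Y\subset P.
\]
\end{lmm}
\begin{proof}
The first claim is Green's formula. By the maximum principle, $\omega(\cdot,I)\le u\le\omega(\cdot,J)$. All three functions vanish on $P$, so their normal derivatives satisfy the same inequalities.
\end{proof}

\subsection{Covering Lemma}

\begin{thm}[Quasi-Additivity Law \cite{KL}]\label{thm:QA}
Let $S$ be a compact bordered Riemann surface. Let $A_1,\dots,A_n$ be disjoint compact smoothly bounded subsurfaces of its interior, not necessarily connected. Put
\[
\mathsf X=W\Big(\bigcup_i A_i,\partial S\Big),\quad
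\mathsf Y=\sum_iW(A_i,\partial S),\quad
\mathsf Z=\sum_iW\Big(A_i,\partial S\cup\bigcup_{k\ne i}A_k\Big).
\]
There is a threshold, depending only on the Euler characteristic of $S$ and the total number of boundary components of the $A_i$, such that $\mathsf Y^2\le2\mathsf X\mathsf Z$ whenever $\mathsf Y$ exceeds it.
\end{thm}

The next lemma is a case of the Covering Lemma of \cite{KL}. Our preimage domain need not be a disk, so we recall how it follows from Theorem~\ref{thm:QA}.

\begin{lmm}[Covering Lemma with a univalent collar]\label{lmm:covering}
Let $G$ be a rational map of degree at most $D$. Let $B,P$ be arcs, and let $B'\supset B$ be a Jordan domain with $\overline{B'}\cap P=\emptyset$. Suppose that $G$ maps a domain $\Lambda'$ conformally onto $B'$, and put $\Lambda=\Lambda'\cap G^{-1}(B)$. Then
\[
W(\Lambda,G^{-1}(P))\le\sqrt{2\,W(B,P)\,W(B,\partial B')}+C_D,
\]
where $C_D$ depends only on $D$.
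\end{lmm}
\begin{proof}
Thicken $B$ and $P$ slightly to smooth closed Jordan disks with no critical values on their boundaries. The left hand side can only increase, and the right hand side changes arbitrarily little.

Let $V=\overline{\Ch\setminus P}$, and let $V'$ be the component of $G^{-1}(V)$ containing $\Lambda'$. Let $S\to V'\to V$ be the Galois closure of $G:V'\to V$. Its degree $N$ is at most $D!$, and it is branched over at most $2D$ points.

The deck group permutes the components $A_1',\dots,A_n'$ of the preimage of $B'$ transitively. Each of them has degree $e=N/n$ over $B'$. Let $A_i$ be the preimage of $B$ in $A_i'$. Then
\[
\mathsf X=N\,W(B,P),\qquad\mathsf Z\le N\,W(B,\partial B'),\qquad\mathsf Y=n\,W(A_1,\partial S).
\]
Let $N'$ be the degree of $S\to V'$. Since $\Lambda'\to B'$ has degree one, the preimage of $\Lambda$ in $S$ is a union of $N'/e$ of the sets $A_i$. Subadditivity gives $N'\,W(\Lambda,\partial V')\le(N'/e)\,W(A_1,\partial S)$. Hence $\mathsf Y\ge N\,W(\Lambda,\partial V')$.

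Finally, $W(\Lambda,\partial V')=W(\Lambda,G^{-1}(P))$, and the threshold in Theorem~\ref{thm:QA} is bounded in terms of $D$.
\end{proof}

\section{Setup of Thurston iteration}\label{sec:setup}

From now on $f,U,\Delta,\theta$ are as in Theorem~\ref{thm:main}, and $h:\D\to\Delta$ is the linearizing map.

\subsection{Quasiregular model}

\begin{lmm}[Model map]\label{lmm:model}
There are a rational map $R$ and a quasiconformal homeomorphism $\xi$ of $\Ch$ such that $F=R\circ\xi$ equals $f$ near $\overline\Delta$, and $\xi$ is conformal outside a compact set $X$ disjoint from $\overline\Delta$.
\end{lmm}
\begin{proof}
If $U=\Ch$, take $R=f$ and $\xi=\mathrm{id}$. Otherwise change coordinates so that $\infty\notin U$. Since $f(\overline\Delta)=\overline\Delta$, we may shrink $U$ so that it is connected and $f(U)\subset\C$.

Take a smooth function $\chi_0:\C\to[0,1]$ with compact support in $U$ that equals $1$ near $\overline\Delta$. Its support contains finitely many critical points of $f$. So there is a closed interval $T\subset(0,1)$ such that $f'\ne0$ on $X=\chi_0^{-1}(T)$. Let $\chi=\beta\circ\chi_0$, where $\beta$ is smooth, equals $0$ to the left of $T$, and equals $1$ to the right of $T$.

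By Runge's theorem there is a rational function $Q$ that is as close to $f$ as we wish in the $C^1$ norm on $\supp\chi_0$. Put $F=\chi f+(1-\chi)Q$. This map is meromorphic outside $X$. On $X$, the derivative $F_{\bar z}=\chi_{\bar z}(f-Q)$ is small and $F_z$ is close to $f'$. Hence $F$ is quasiregular, and we take its Sto\"ilow factorization, normalized by $\xi(\infty)=\infty$.
\end{proof}

Fix the model. Cover $\xi(X)$ by finitely many open round disks $D_i$, with centers $y_i$, whose doubles are disjoint from $\xi(\overline\Delta)$. Fix a smooth function $\chi_\xi:\Ch\to[0,1]$ that vanishes near $\xi(X)$ and equals $1$ outside $\bigcup D_i$.

\subsection{The marked curve}

Choose $r\in(0,1)$ so that the curve
\[
\Gamma=\{h(re^{2\pi it}):t\in\T\}
\]
contains no critical value of $R$. This excludes finitely many $r$. We identify $\Gamma$ with $\T$ via the parameter $t$, so that $F|_\Gamma$ is the rotation by $\theta$.

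Below, $C$ denotes constants that depend only on $\theta$ and the data fixed in the previous subsection. Constants $C_m$ may also depend on the parameter $m$. \emph{No constant depends on $r$.}

\begin{defn}[$W_\lambda$ and $\cK$]
For an arc $I\subset\Gamma$ with $\lambda|I|\le1/2$, put
\[
P_\lambda(I)=\overline{\Gamma\setminus\lambda I},\qquad W_\lambda(I)=W(I,P_\lambda(I)),\qquad
\cK=\sup_{|I|\le1/10}W_5(I).
\]
\end{defn}

The number $\cK$ is finite, because $z\mapsto h(rz)$ extends from $\overline\D$ to a quasiconformal map of the sphere. Our goal is to bound $\cK$ independently of $r$.

Composing the potential with $F$ gives a rough estimate for one step:
\begin{equation}\label{eq:onestep}
W_\lambda(I)\le C\,W_\lambda(F(I)).
\end{equation}

\begin{defn}[The measure $\nu$]
For an arc $J\subset\Gamma$ put
\[
\nu(J)=|J|+\sum_v\omega(v,J)+3\sum_i\omega\big(y_i,\xi(J-\theta)\big).
\]
The first sum runs over the critical values of $R$. In the second sum, harmonic measure refers to the curve $\xi(\Gamma)$.
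\end{defn}

The measure $\nu$ depends on $r$, but its total mass does not.

\begin{defn}[Short and regular orbits]
Write $I_k=F^k(I)$. The orbit $I_0,\dots,I_j$ is \emph{short} if $|I|\le1/10$ and $j\le A/|I|$. It is \emph{regular} if $\nu(5I_k)\le1/2$ for $1\le k\le j$.
\end{defn}

Let the orbit be short, and let $1\le\lambda\le1/(2|I|)$. By Lemma~\ref{lmm:rot}(2), the arcs $\lambda I_k$ cover each point at most $C\lambda$ times. Therefore
\begin{equation}\label{eq:sum}
\sum_{k=1}^j\nu(\lambda I_k)\le C\lambda .
\end{equation}

\subsection{Thurston iteration along a chain}\label{subsec:chain}

Write $F^j=g_{2j}\circ\dots\circ g_1$, where $g_n=\xi$ for odd $n$ and $g_n=R$ for even $n$. Denote the images of $\Gamma$, $I$, $\lambda I$ and $P_\lambda(I)$ under $g_n\circ\dots\circ g_1$ by $\Gamma^n$, $I^n$, $\lambda I^n$ and $P^n_\lambda$. Thus $\Gamma^n$ is $\Gamma$ or $\xi(\Gamma)$, and $I^{2k}=I_k$.

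Let $E_n=\bigcup D_i$ for odd $n$. For even $n$, let $E_n$ be the set of critical values of $R$. Then $g_n$ has conformal inverse branches on every simply connected domain disjoint from $E_n$. By the definition of $\nu$ and Harnack's inequality,
\begin{equation}\label{eq:E}
\omega(y,\lambda I^n)\le\nu_n^\lambda:=\nu(\lambda I_{\lceil n/2\rceil})\qqu\text{for all }y\in E_n .
\end{equation}

Later we replace the maps $g_n$ by other quasiregular maps $\tilde g_n$, and put $G_n=\tilde g_n\circ\dots\circ\tilde g_1$. Pulling back the standard conformal structure successively by $\tilde g_n,\dots,\tilde g_1$ gives a quasiconformal homeomorphism $\varphi_n$ and a Thurston diagram
\begin{center}
\begin{tikzcd}
\Ch \arrow[r,"\varphi_n"] \arrow[d,"G_n"'] & \Ch \arrow[d,"G_n\circ\varphi_n^{-1}"] \\
\Ch \arrow[r,"\mathrm{id}"] & \Ch
\end{tikzcd}
\end{center}
whose right hand arrow is a rational map. We have no useful bound on the dilatation of $\varphi_n$. Instead, we control its effect on one particular width.

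\section{Pull-back of widths}\label{sec:pullback}

\subsection{Univalent collars}

\begin{lmm}[Collar along a regular orbit]\label{lmm:collar}
Let $I_0,\dots,I_j$ be a short regular orbit. There are Jordan domains $B^n\supset I^n$, $0\le n\le 2j$, such that
\begin{enumerate}
\item $g_n$ maps $B^{n-1}$ conformally onto $B^n$;
\item $\overline{B^0}\cap P_5^0=\emptyset$, and $\omega(\cdot,5I^n)>\nu_n^5$ on $\overline{B^n}$ for $n\ge1$;
\item $W(I_j,\partial B^{2j})\le C\,W_5(I_j)$.
\end{enumerate}
In particular, $W_5(I_0)\le C\,W_5(I_j)$.
\end{lmm}
\begin{proof}
By downward induction we construct simply connected domains $O^n\supset I^n$ disjoint from $P^n_5$. Let $p_n$ be the potential of $(I^n,\partial O^n)$, which vanishes outside $O^n$. We start with $O^{2j}=\Ch\setminus P_5^{2j}$.

Suppose $O^n$ is constructed. The function $p_n$ is subharmonic off $\Gamma^n$, is at most $1$, and vanishes on $P_5^n$. Hence $p_n\le\omega(\cdot,5I^n)$. Put $\tau=\nu_n^5\le1/2$. By \eqref{eq:E}, the Jordan domain $\{p_n>\tau\}$ is disjoint from $E_n$. So it carries a conformal branch of $g_n^{-1}$ that takes $I^n$ to $I^{n-1}$.

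Let $O^{n-1}$ be the image of this branch. It is disjoint from $P^{n-1}_5$, because $g_n(P_5^{n-1})=P^n_5$. By \eqref{eq:level},
\[
\cD(p_{n-1})=\cD(p_n)/(1-\tau)\le e^{2\tau}\cD(p_n).
\]
Multiplying these inequalities and using \eqref{eq:sum}, we get $\cD(p_0)\le C\,W_5(I_j)$.

Now take $B^0=\{p_0>1/2\}$, and let $B^n$ be its successive images. Properties (1) and (2) hold by construction. Since $W(I_j,\partial B^{2j})=2\cD(p_0)$, so does (3). Finally, $W_5(I_0)\le\cD(p_0)$.
\end{proof}

\subsection{Removing distant critical values}

Fix $m\ge5$ and a short regular orbit with $m|I|\le1/2$. Let $B^n$ be the collars from Lemma~\ref{lmm:collar}. Abbreviate
\[
P^n=P^n_m,\qquad\psi_n=\omega(\cdot,mI^n).
\]

\begin{lmm}[Modified chain]\label{lmm:chain}
For $1\le n\le2j$ there are quasiregular maps $\tilde g_n:\Ch\to\Ch$ and Lipschitz functions $\chi_n:\Ch\to[0,1]$ such that
\begin{enumerate}
\item $\tilde g_n=g_n$ on $B^{n-1}$;
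\item $\chi_n=1$ on $I^n$, and $\int\psi_n^2|\nabla\chi_n|^2\le C\nu_n^m$;
\item for $\Omega_n=\{\chi_n>0\}\setminus P^n$, the set $\tilde g_n^{-1}(\Omega_n)$ is disjoint from $P^{n-1}$, and $\tilde g_n$ is holomorphic on it;
\item the degree of $\tilde g_{2j}\circ\dots\circ\tilde g_1$ is at most $C_m$.
\end{enumerate}
\end{lmm}
\begin{proof}
For odd $n$, take $\tilde g_n=\xi$ and $\chi_n=\chi_\xi$. The gradient of $\chi_\xi$ vanishes outside $E_n$, so (2) follows from \eqref{eq:E}. Properties (1) and (3) are immediate.

For even $n$ with $\nu_n^m>1/4$, take $\tilde g_n=R$ and $\chi_n=1$. By \eqref{eq:sum} there are at most $Cm$ such $n$. In the remaining case $\tilde g_n$ will be a homeomorphism, and (4) will follow.

So let $n$ be even and $\nu_n^m\le1/4$.

\emph{Slits.} Let $v$ be a critical value of $R$. Map the side of $\Gamma$ containing $v$ conformally onto the strip $\{0<\operatorname{Im}\zeta<\pi\}$, so that $P^n$ corresponds to the lower boundary line. Then $\psi_n=\operatorname{Im}\zeta/\pi$. We may assume that $v$ corresponds to $i\pi\tau$, where $0<\tau=\psi_n(v)\le1/4$. Let $s_v$ be the arc corresponding to the segment $[0,i\pi\tau]$. Put
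\[
\Omega=\Ch\setminus\Big(P^n\cup\bigcup_vs_v\Big).
\]
Any two slits are disjoint or nested, unless they lie on opposite sides of $\Gamma$ and share only a foot. So $\Omega$ is the complement of a tree. It is simply connected and contains no critical value of $R$.

We claim that $\overline{B^n}\subset\Omega$. In the coordinate $e^\zeta$, the arc $5I^n$ lies on the negative axis. For $x<0$, the Poisson kernel at $e^{i\phi}$,
\[
\frac{\sin\phi}{\pi(1+x^2-2x\cos\phi)},
\]
increases for $0\le\phi\le\pi/2$. Hence on $s_v$ we have $\omega(\cdot,5I^n)\le\omega(v,5I^n)\le\nu_n^5$. On $P^n$ this function vanishes. The claim now follows from Lemma~\ref{lmm:collar}(2).

\emph{The function $\chi_n$.} In the strip coordinate of $v$, let $\chi_v=0$ for $|\zeta|\le2\pi\tau$ and $\chi_v=1$ for $|\zeta|\ge3\pi\tau$, and interpolate linearly in $|\zeta|$. Put $\chi_v=1$ on the other side of $\Gamma$. Then $\int\psi_n^2|\nabla\chi_v|^2\le C\tau^2$.

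Points have zero capacity. So there is a Lipschitz function $\chi'$ with values in $[0,1]$ and with $\cD(\chi')\le\nu_n^m$ that equals $1$ on $I^n$ and vanishes near the two endpoints of $P^n$.

Let $\chi''=\min\{1,(\psi_n/\delta-1)_+\}$ with $\delta<1/2$. The gradient of $\psi_n$ is bounded on $\supp\chi'$. Hence
\[
\int_{\supp\chi'}\psi_n^2|\nabla\chi''|^2\le4\int_{\supp\chi'\cap\{\psi_n<2\delta\}}|\nabla\psi_n|^2\le\nu_n^m
\]
if $\delta$ is small enough. The product $\chi_n=\chi'\chi''\prod_v\chi_v$ is Lipschitz, has compact support in $\Omega$, and satisfies (2).

\emph{The map $\tilde g_n$.} Let $b$ be the branch of $R^{-1}$ on $\Omega$ that takes $I^n$ to $I^{n-1}$. It maps $B^n$ onto $B^{n-1}$. Choose a smooth closed Jordan disk in $\Omega$ that contains $\overline{B^n}\cup\supp\chi_n$. Extend the restriction of $b$ to this disk to an orientation-preserving diffeomorphism of $\Ch$, and let $\tilde g_n$ be its inverse. Then (1) holds. On $\tilde g_n^{-1}(\Omega_n)=b(\Omega_n)$ we have $\tilde g_n=R$. Since $R(P^{n-1})=P^n$, this gives (3).
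\end{proof}

\subsection{Long-range widths}

\begin{prp}[Pull-back along a regular orbit]\label{prp:long}
For a short regular orbit and $5\le m\le1/(2|I|)$,
\[
W_m(I_0)\le C\sqrt{W_m(I_j)\,W_5(I_j)}+C_m ,
\]
where $C$ does not depend on $m$.
\end{prp}
\begin{proof}
Run the Thurston iteration of Subsection~\ref{subsec:chain} for the chain of Lemma~\ref{lmm:chain}, with $G_0=\varphi_0=\mathrm{id}$. Let $D\le C_m$ be the degree of $G_{2j}$. Note that $G_n(I_0)=I^n$. Put
\[
w_n=W\big(\varphi_n(I_0),\varphi_n(G_n^{-1}(P^n))\big),
\]
so that $w_0=W_m(I_0)$. We claim that
\begin{equation}\label{eq:w}
w_{n-1}\le w_n+CD\,\nu_n^m .
\end{equation}

Give the source sphere the conformal structure defined by $\varphi_n$, in which $G_n$ is holomorphic. Let $u$ be the potential of $(I_0,G_n^{-1}(P^n))$ in this structure. Both $u$ and $\psi_n\circ G_n$ are harmonic off $G_n^{-1}(\Gamma^n)$. Over $P^n$ we have $u=0$. Over the rest of $\Gamma^n$ we have $\psi_n\circ G_n=1\ge u$. By the maximum principle,
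\[
u\le\psi_n\circ G_n .
\]
Put $\tilde u=(\chi_n\circ G_n)\,u$. By \eqref{eq:cut} and Lemma~\ref{lmm:chain}(2),
\[
\cD(\tilde u)\le w_n+D\int\psi_n^2|\nabla\chi_n|^2\le w_n+CD\,\nu_n^m .
\]

The function $\tilde u$ equals $1$ on $I_0$ and vanishes outside $G_n^{-1}(\Omega_n)$. By Lemma~\ref{lmm:chain}(3), this open set is disjoint from $G_{n-1}^{-1}(P^{n-1})$, and the conformal structures defined by $\varphi_n$ and $\varphi_{n-1}$ coincide on it. So $\tilde u$ is admissible for $w_{n-1}$, and it has the same energy in both structures. This proves \eqref{eq:w}.

Summing \eqref{eq:w} and using \eqref{eq:sum}, we get $W_m(I_0)\le w_{2j}+C_m$.

By Lemma~\ref{lmm:chain}(1), the rational map $G=G_{2j}\circ\varphi_{2j}^{-1}$ sends $\varphi_{2j}(B^0)$ conformally onto $B^{2j}$. Apply Lemma~\ref{lmm:covering} with $B=I_j$, $B'=B^{2j}$ and $P=P_m(I_j)$. Together with Lemma~\ref{lmm:collar}(3), it gives
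\[
w_{2j}\le C\sqrt{W_m(I_j)\,W_5(I_j)}+C_D. \qedhere
\]
\end{proof}

It remains to drop the assumption of regularity.

\begin{thm}[Pull-back of widths]\label{thm:pullback}
There are constants $C$ and $a>0$, and for every $m\ge5$ a constant $C_m$, such that the following holds for every short orbit $I_0,\dots,I_j$.
\begin{enumerate}
\item $W_5(I_0)\le C\,W_5(I_j)$.
\item Let $m|I|\le1/2$ and $0<\varepsilon<1$. If $W_m(I_j)\le\varepsilon\cK$ and $\cK\ge C_m/\varepsilon$, then $W_m(I_0)\le C\varepsilon^a\cK$.
\end{enumerate}
\end{thm}
\begin{proof}
By \eqref{eq:sum}, the number of indices $k$ with $\nu(5I_k)>1/2$ is bounded. So the orbit splits into at most $n_0$ pieces, each of which is a single step or a short regular orbit. Here $n_0$ depends only on the model and on $\theta$. Statement (1) follows from \eqref{eq:onestep} and Lemma~\ref{lmm:collar}.

For (2), take $C_m$ from Proposition~\ref{prp:long}, and follow the ratio $y=W_m/\cK$ backwards along the orbit. A single step replaces $y$ by at most $Cy$. Since $W_5\le\cK$, a regular piece replaces $y$ by at most $C\sqrt y+\varepsilon$. We start with $y\le\varepsilon$, so we end with $y\le C\varepsilon^a$, where $a=2^{-n_0}$.
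\end{proof}

\section{Geometry of the marked curve}\label{sec:geometry}

The two lemmas of this section hold for any analytic Jordan curve parametrized by harmonic measure from one side.

\subsection{Arcs of small long-range width}

\begin{lmm}[Averaging]\label{lmm:average}
Let $N\ge2$ be an integer and $\lambda=5(5N)^{N-1}$. For every $s\in(0,1/(2\lambda)]$ there is an arc $J$ with $|J|=s$ and
\[
W_\lambda(J)\le C\cK/N ,
\]
where $C$ is an absolute constant.
\end{lmm}
\begin{proof}
Let $d$ be the distance on $\T$. We first show that for $0<\delta\le1/2$,
\begin{equation}\label{eq:L}
\cL\{(y,z):d(y,z)\ge\delta\}\le C\cK/\delta .
\end{equation}
Divide $\T$ into at most $C/\delta$ equal arcs $I$ of length at most $\delta/5$. If $y\in I$ and $d(y,z)\ge\delta$, then $z\in P_5(I)$. By Lemma~\ref{lmm:flux}, $\cL(I\times P_5(I))\le W_5(I)\le\cK$. Summing over $I$ gives \eqref{eq:L}.

For $x\in\T$ and $0\le k<N$, let $J_k$ be the arc of length $s_k=(5N)^ks$ centered at $x$. Let $u_k$ be the potential of $(J_k,P_5(J_k))$, and let $\sigma_k$ be its flux measure on $P_5(J_k)$.

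If $k<l$, then $u_l=1$ on $J_{k+1}$. Green's formula and Lemma~\ref{lmm:flux} give
\[
\cD(u_k,u_l)=\int(1-u_l)\,d\sigma_k\le\sigma_k(\Gamma\setminus J_{k+1})\le\cL\big(5J_k\times(\Gamma\setminus J_{k+1})\big).
\]
A pair $(y,z)$ in the last set satisfies $d(y,z)\ge\frac52(N-1)s_k$. Moreover, a given pair belongs to this set only for $x$ in an arc of length $5s_k$. By Fubini's theorem and \eqref{eq:L},
\[
\int_\T\cD(u_k,u_l)\,dx\le5s_k\cdot\frac{C\cK}{(N-1)s_k}\le\frac{C\cK}N .
\]

The function $\bar u=\frac1N\sum_ku_k$ equals $1$ on $J_0$ and vanishes on $P_\lambda(J_0)$. Since $\cD(u_k)\le\cK$, the average of $\cD(\bar u)$ over $x$ is at most $\cK/N+C\cK/N$. So $J=J_0$ works for some $x$.
\end{proof}

\subsection{From long range to short range}

The next lemma combines the shortest interval argument of Herman and \'Swi\c{a}tek \cite{Sw} with a simple form of the localization of wide families used in \cite{DL}.

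\begin{lmm}[Cutting at two small arcs]\label{lmm:cut}
Let $m\ge5$ be an integer and $0<s\le1/8$. There are arcs $J,Y_1,Y_2$ with $|J|=s$ and $|Y_1|=|Y_2|=s/m$ such that
\[
W_3(J)\le W_m(Y_1)+W_m(Y_2)+C_m .
\]
\end{lmm}
\begin{proof}
Let $\mu$ be harmonic measure from some point on the outer side of $\Gamma$, that is, the side not containing $h(0)$. Let $J$ minimize $\mu$ among all arcs of length $s$.

Each of the two components of $3J\setminus J$ has $\mu$-measure at least $\mu(J)$. Divide it into $m$ equal arcs. Among those of $\mu$-measure at least $\mu(J)/m$, select the one closest to $J$. This defines $Y_1$ and $Y_2$.

Let $M\supset J$ and $M'\supset P_3(J)$ be the closures of the two components of $\Gamma\setminus(Y_1\cup Y_2)$. Then
\[
\mu(M)\le3\mu(J)\le3m\,\mu(Y_i),\qquad|M|\le3m|Y_i| .
\]
So in the uniformization of either side of $\Gamma$ by a disk, the arcs separating $M$ from $M'$ are at least $1/(3m)$ times as long as $M$. Hence the family of curves that join $M$ to $M'$ within one side of $\Gamma$ has width at most $C_m$.

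Now consider a curve from $J$ to $P_3(J)$. If it avoids $Y_1\cup Y_2$, then it contains a subcurve that joins $M$ to $M'$ within one side of $\Gamma$.

Suppose instead that it meets $Y_i$. The distances from $Y_i$ to $J$ and to $P_3(J)$ add up to $(m-1)|Y_i|$. So one of these two sets lies in $P_m(Y_i)$, and the curve contains a subcurve from $Y_i$ to $P_m(Y_i)$.

The lemma follows from subadditivity of extremal width.
\end{proof}

\section{Compact family of curves}\label{sec:compact}

We first bound $\cK$, and then translate the bound into compactness.

\begin{thm}[Uniform bound]\label{thm:bound}
There is a constant $\cK_0$, independent of $r$, such that $\cK\le\cK_0$.
\end{thm}
\begin{proof}
Let $N$ be a large integer, to be fixed below. Put
\[
\lambda=5(5N)^{N-1},\qquad m=3\lambda,\qquad\varepsilon=C_1/N<1,
\]
where $C_1$ is the constant of Lemma~\ref{lmm:average}. We may assume that $\cK\ge C_m/\varepsilon$, with $C_m$ as in Theorem~\ref{thm:pullback}, since otherwise $\cK$ is already bounded in terms of $N$.

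\emph{All long-range widths are small.} Let $Y$ be any arc with $m|Y|\le1/8$. By Lemma~\ref{lmm:average} there is an arc $J$ with $|J|=2|Y|$ and $W_\lambda(J)\le\varepsilon\cK$. By Lemma~\ref{lmm:rot}(1), we have $F^j(Y)\subset J$ for some $j\le A/|Y|$. Then $\lambda J\subset mF^j(Y)$, so $W_m(F^j(Y))\le\varepsilon\cK$. Theorem~\ref{thm:pullback}(2) gives
\begin{equation}\label{eq:small}
W_m(Y)\le C\varepsilon^a\cK .
\end{equation}

\emph{All short-range widths are small.} Let $I$ be any arc with $|I|\le1/10$. By Lemma~\ref{lmm:cut} and \eqref{eq:small}, there is an arc $J'$ with $|J'|=\frac54|I|$ and
\[
W_3(J')\le2C\varepsilon^a\cK+C_m .
\]
By Lemma~\ref{lmm:rot}(1), we have $F^j(I)\subset J'$ for some $j\le A/|I|$. Then $3J'\subset5F^j(I)$. Theorem~\ref{thm:pullback}(1) gives $W_5(I)\le C\,W_3(J')$.

Taking the supremum over $I$, we obtain
\[
\cK\le C'\varepsilon^a\cK+C_m' ,
\]
where $C'$ and $a$ do not depend on $N$. Fix $N$ so that $C'\varepsilon^a\le1/2$. Since $\cK$ is finite, $\cK\le2C_m'$.
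\end{proof}

\begin{thm}[Compactness]\label{thm:compact}
There is $K$, independent of $r$, such that $z\mapsto h(rz)$ extends from $\overline\D$ to a $K$-quasiconformal homeomorphism $H_r$ of $\Ch$.
\end{thm}
\begin{proof}
Let $B,P\subset\Gamma$ be arcs with $d(B,P)\ge\delta\min\{|B|,|P|\}$, where $0<\delta\le1$. Divide the shorter one into at most $C/\delta$ arcs $I$ with $|I|\le1/10$ and with $5I$ disjoint from the longer one. This gives $W(B,P)\le C\cK_0/\delta$.

Take four points of $\Gamma$ that make the inner side a quadrilateral of modulus one. Both pairs of opposite sides then satisfy the condition above, with an absolute $\delta$. So the same four points make the outer side a quadrilateral whose modulus lies in $[1/C,C]$.

Uniformize both sides by half-planes, so that the same point of $\Gamma$ goes to infinity. Apply the last statement to the points $x-t,\,x,\,x+t,\,\infty$ of the inner boundary. It shows that the boundary correspondence is quasisymmetric, with a constant independent of $r$. By the Beurling--Ahlfors theorem \cite{BA}, it extends to a $K$-quasiconformal map of the half-plane.

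This provides a $K$-quasiconformal map from $\Ch\setminus\overline\D$ onto the outer side of $\Gamma$, with boundary values $h(rz)$. The unit circle is removable for quasiconformal maps, so we can glue the two maps together.
\end{proof}

\section{Proof of Quasidisk Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As $r\to1$, the maps $H_r$ of Theorem~\ref{thm:compact} converge on $\D$ to the injective map $h$. In particular, their values at three fixed points of $\D$ have distinct limits. By compactness of $K$-quasiconformal maps \cite{LV}, a subsequence converges uniformly to a $K$-quasiconformal homeomorphism of $\Ch$. The limit extends $h$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:entire}]
After passing to an iterate, we may assume that $\Delta$ is invariant. Theorem~\ref{thm:main} with $U=\C$ shows that (1) implies (2). Clearly (2) implies (3).

Assume (3), so that $h$ extends to a homeomorphism $\overline\D\to\overline\Delta$. If $\Delta$ were unbounded, then $h(\zeta)=\infty$ for some $\zeta\in\partial\D$. The point $z=h(e^{-2\pi i\theta}\zeta)$ would be finite, and by continuity $f(z)=\infty$. This is impossible for an entire function.
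\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ring}]
We use Shishikura's surgery \cite{Sh}. Let $U\supset\overline{\mathcal A}$ be the domain of $f$. Let $\gamma\subset\mathcal A$ be an invariant analytic Jordan curve, and let $V$ be either component of $\Ch\setminus\gamma$.

Extend the linearizing coordinate on $\gamma$, suitably oriented, to a quasiconformal map $\phi:\overline V\to\overline\D$. Let $g$ be the $\phi$-conjugate of the rotation on $V$, and let $g=f$ on $U\setminus V$. Pull back the conformal structure defined by $\phi$ along the orbits of $g$ that enter $V$, and keep the standard structure at all other points. The resulting structure is $g$-invariant. It has bounded dilatation, because $g$ is holomorphic outside $\overline V$.

After straightening, $g$ becomes holomorphic near the closure of the image of $V\cup\mathcal A$. This image is a rotation disk of bounded type, so it is a quasidisk by Theorem~\ref{thm:main}. Hence the boundary component of $\mathcal A$ that lies outside $V$ is a quasicircle. The other choice of $V$ treats the other component.
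\end{proof}

\end{document}
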